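\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\tK}{\widetilde{\mathcal{K}}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\nc}{\mathfrak{n}^{\rm nc}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}

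\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On tangencies with special subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shimura variety, Hodge locus, Kodaira--Spencer map, singular intersection, height}
\subjclass{11G, 14D, 14G}

\begin{abstract}
Let $Y$ be a Hodge generic subvariety of a Shimura variety of abelian type. We consider the points $s\in Y$ for which the smallest special subvariety through $s$ is proper and tangent to $Y$, and we show that they are not Zariski dense in $Y$. The main ingredient is a height inequality for Hodge classes which deform to first order. It follows, for instance, that {\it a non-special curve on a Shimura surface is tangent to special curves at only finitely many points}, and that {\it outside a proper closed subset of the base of a family of K3 surfaces, the Noether--Lefschetz locus is smooth wherever the Picard number jumps by one}.
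\end{abstract}
\maketitle

\begin{sloppypar}

This paper is concerned with the multiplicities with which a fixed subvariety of a Shimura variety meets the special subvarieties. A curve usually meets the special divisors in a dense set of points. Tangency is one more condition, and one expects it to hold only finitely often.

For algebraic groups, this problem of ``singular intersections'' has been solved for curves in $\mathbb G_m^2$ \cite{MM}, in elliptic surfaces \cite{CDMZ}\cite{UU}, in abelian schemes over a curve \cite{Ot} and in split semiabelian varieties \cite{BCO}. For the $j$-function, there are related results in \cite{Sp}\cite{As} and in F.~Ballini's thesis. We know the latter only through \cite{BCO}, and claim no priority for the special case of $Y(1)^n$. For general Shimura varieties the problem has remained open, to our knowledge. The proof in \cite{BCO} relies on the Zilber--Pink conjecture for curves, which in the Shimura setting is known only in special cases such as $Y(1)^3$ \cite{Pa}.

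We approach the problem through an abelian scheme $A$ over a smooth complex variety $S$, a subvariation $\bW$ of a tensor construction on $\End H_1(A_s,\Q)$, and the Kodaira--Spencer map $\theta$. A Hodge class $\lambda$ at $s$ is called {\it stationary} if $\theta(\lambda)=0$, that is, if it stays Hodge to first order. It is called {\it generic} if it stays Hodge near $s$.

\medskip
We prove that {\it for $s$ in a dense Zariski open subset of $S$, if all the Hodge classes of $\bW_s$ are stationary, then they are all generic} (\ref{main}).

We deduce that {\it if $Y$ is a Hodge generic subvariety of a Shimura variety $X$ of abelian type, the points $s$ at which the smallest special subvariety $\langle s\rangle$ through $s$ is proper and tangent to $Y$ are not Zariski dense in $Y$} (\ref{shim}). There is no condition on the dimension of $Y$, on its field of definition or on its behaviour at the boundary.

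\medskip
For a Hodge generic curve, this leaves only the tangencies at points of special subvarieties of codimension $\geq 2$, and so reduces the problem to the Zilber--Pink conjecture. We show unconditionally that {\it the set of all tangencies is finite if $X$ is a Shimura surface, a Hilbert modular variety or $Y(1)^n$} (\ref{curves}). For other $X$ we do not control these remaining points; doing so would prove a further case of the Zilber--Pink conjecture (\ref{limit}). We end with the case of K3 surfaces (\ref{k3}).

\medskip
Our proof follows the Pila--Zannier strategy, in the form of \cite{HP}. The new point is that {\it the height of $s$ is at most logarithmic in the degree of $s$ and the norm of an isolated stationary class} (\ref{height}); compare Habegger's conjecture on weakly bounded height \cite{Ha}. It comes from the negativity of the kernel of $\theta$, due to Griffiths and Zuo \cite{Gr}\cite{Zu}, which we turn into a height inequality much as is done for the Betti form in \cite{DGH}. As in \cite{BCO}, the logarithmic bound is then played against a polynomial bound for generators. Here the latter is an extension to Hodge tensors of the Masser--W\"ustholz estimates (\ref{small}).

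Section 1 gathers the facts that we use about Hodge tensors. Sections 2, 3 and 4 are independent of each other, and are put together in section 5.

\section{Preliminaries}

\subsection{Hodge tensors and the Kodaira--Spencer map}
Let $A$ be a polarized abelian scheme of relative dimension $g$ over a smooth connected complex variety $S$. Let $\bH$ be the local system of the $H_1(A_s,\Z)$, and $\sH$ the corresponding algebraic vector bundle, with its Gauss--Manin connection $\nabla$ and its Hodge filtration
$$0\to \omega_{A^t}\to \sH\to \Lie A\to 0 .$$
We fix a finite direct sum $\bV$ of tensor powers of $\End\bH$. This is a variation of Hodge structure of weight $0$, polarized by means of the form $\Tr(xy^\dagger)$, where $\dagger$ is the Rosati involution. We denote by $V$ its fibre, by $(\sV,F^\bullet)$ the filtered bundle, and by $|\cdot|$ the Hodge norm. A real vector of $F^0_s$ has type $(0,0)$.

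The connection induces the $\sO_S$-linear {\it Kodaira--Spencer map}
$$\theta:\ \gr^0\sV\to \Omega^1_S\otimes \gr^{-1}\sV .$$
Let $\sK_s$ be the kernel of $\theta$ at $s$, and $\tK_s$ its inverse image in $F^0_s$. By definition of $\theta$,
\begin{equation}\label{key}
\text{if $v$ is a section of $\tK$ along a map to $S$, then $\nabla v$ has values in $F^0$.}
\end{equation}

\begin{defn}
A Hodge class $\lambda\in V_\Q\cap F^0_s$ is {\it stationary} if $\lambda\in\tK_s$. It is {\it generic} if its flat continuation lies in $F^0$ near $s$. For a subvariation $\bW\subset\bV_\Q$, we denote by $\Sigma(\bW)$ the set of $s\in S(\C)$ such that the Hodge classes of $\bW_s$ are all stationary, but not all generic.
\end{defn}

Thus $\Sigma(\bW)$ consists of the points where the locus of the Hodge classes of $\bW_s$ is a proper analytic subspace with Zariski tangent space $T_sS$. The definition makes sense for any variation of weight $0$. For a smooth morphism $\varphi$ one has
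\begin{equation}\label{pull}
\Sigma(\varphi^*\bW)=\varphi^{-1}\Sigma(\bW).
\end{equation}

\subsection{Mumford--Tate groups and monodromy}
Let $M_s$ be the Mumford--Tate group of $A_s$, and $\fm_s$ its Lie algebra. It is constant outside a countable union of proper subvarieties of $S$. The points outside this union are called Hodge generic.

\begin{lemma}\label{types}
The groups $M_{s,\C}$ fall into finitely many conjugacy classes in $GL_{2g}(\C)$.
\end{lemma}

\begin{proof}
A maximal torus is generated by those of its cocharacters which are conjugate to a Galois conjugate of the Hodge cocharacter, and these have weights $0$ and $1$. Once diagonalized, it therefore belongs to a finite list. The roots are differences of weights, and determine the coroots through the trace form. Finally, a connected reductive group with a representation is determined by its root datum and the weights.
\end{proof}

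Since $M_s$ is reductive and contains the homotheties, it is the pointwise stabilizer of the Hodge classes of $\bV_s$ if $\bV$ is large enough. By the lemma, one $\bV$ works for all $s$.

For an irreducible subvariety $Z\subset S$, let $N_Z$ be the connected algebraic monodromy group of $\bH$ on the smooth locus of $Z$. It is semisimple \cite[4.2]{D1}, and normal in the generic Mumford--Tate group of $Z$ \cite[Th.~1]{A1}. By the theorem of the fixed part \cite[4.1]{D1}, its invariants in any tensor construction form a variation which is locally constant along $Z$. We set $G=N_S$.

\begin{lemma}\label{nc}
Let $z$ be a smooth point of $Z$, and $N$ a connected normal $\Q$-subgroup of $N_Z$ with Lie algebra $\fn$. Let $\nc$ be the sum of the non-compact simple ideals of $\fn_\R$.
\begin{enumerate}
\item If $\lambda\in V_\R\cap F^0_z$ and $\fn\lambda\subset F^0_z$, then $\nc\lambda=0$.
\item If $\lambda\in V_\Q$ and $\nc\lambda=0$, then $N$ fixes $\lambda$.
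\item If $N=N_Z$, the Hodge filtration of the subspace of $V_\C$ killed by $\nc$ is locally constant along the smooth locus of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra $\fn$ is a Hodge substructure of $\End \bH_z$, on which the Weil operator acts as a Cartan involution. Hence $\nc_\C$ is generated by $\fn^{-1,1}$ and $\fn^{1,-1}$. In (1), $\fn^{-1,1}\lambda\subset V^{-1,1}\cap F^0_z=0$, and $\fn^{1,-1}\lambda=0$ by conjugation.

(2) No $\Q$-simple factor of $N_Z$ is compact, since a Zariski dense subgroup preserves a lattice. The annihilator of the $\fn$-module generated by $\lambda$ is a rational ideal containing $\nc$, so it is $\fn$.

(3) The subspace is a real subvariation. For $\xi\in T_zZ$, the Kodaira--Spencer class $\theta_\xi\in(\End\bH_z)^{-1,1}$ kills all the $N$-invariant tensors. As $N$ is reductive, $\theta_\xi\in\fn^{-1,1}\subset\nc_\C$. So the subvariation has zero Kodaira--Spencer map.
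\end{proof}

\subsection{Absolute Hodge classes}\label{abs}
Assume that $A/S$ is defined over a number field $k\subset\Qb\subset\C$. By Deligne's theorem \cite{D3}, Hodge classes on abelian varieties are absolute Hodge. We use the following consequences.

The subvarieties on which $M_s$ drops are defined over $\Qb$. If $s\in S(\Qb)$ and $\lambda\in V_\Z$ is a Hodge class at $s$, its de Rham component is defined over $\Qb$. For $\sigma\in{\rm Gal}(\Qb/k)$, the conjugates of the de Rham and $\ell$-adic components of $\lambda$ come from a Hodge class $\lambda^\sigma$ at $s^\sigma$. This class is integral, and $|\lambda^\sigma|=|\lambda|$. It is stationary if $\lambda$ is, since $\theta$ is defined over $k$. The equality of norms holds more generally at every complex embedding of $k(s)$.

Assume moreover that $A$ has a level $3$ structure over $k$. Then ${\rm Gal}(\Qb/k(s))$ acts on the lattice of Hodge classes through a finite group which is trivial modulo $3$, hence trivially. So these classes are defined over $k(s)$, and the $\ell$-adic representation of $A_s$ takes values in $M_s(\Q_\ell)$.

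\subsection{Models and norms}\label{std}
We say that $A/S$ is in {\it standard form} if:
\begin{itemize}
\item $S$ is a smooth geometrically connected closed subvariety of an affine space $\mathbb A^n_k$ over a number field $k$;
\item $A$ is principally polarized, with a level $3$ structure over $k$;
\item the algebraic monodromy group is connected, and $\theta$ has constant rank;
\item $S$ is dense and open in the generic fibre of a projective $\sO_k$-scheme $\sS$, on which $A$ extends to a semi-abelian scheme, and the coordinates extend to a morphism $\sS_k\to\bP^n$.
\end{itemize}
Any abelian scheme over a smooth connected $\Qb$-variety can be put in this form by an \'etale base change and an isogeny. For the last condition, this is Gabber's lemma \cite[\S 1]{D4}.

Let $\omega$ be the bundle of invariant differentials on $\sS$. The bundle $\gr^0\sV$ is a direct sum of tensor products of $\omega$ and $\omega^\vee$, with equally many factors of each kind. It therefore extends to a vector bundle $\sE$ on $\sS$, which we endow with a continuous hermitian metric.

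For $s\in S(\C)$, set $\delta(s)=1+\log^+\max_i|x_i(s)|$. For $s\in S(\Qb)$, set $d(s)=[k(s):\Q]$, and let $h(s)$ be $1$ plus the Weil height. The average of $\delta$ over the complex embeddings of $k(s)$ is at most $h(s)$. The letter $c$ denotes positive constants which depend only on the fixed data, and may change from line to line.

The theory of degenerations \cite{CKS}\cite{FC} gives the following.
\begin{itemize}
\item[(a)] On $S(\C)$, the Hodge metric and the metric of $\sE$ agree up to a factor $(2\delta)^c$. The same holds for the conjugates of $S$.
\item[(b)] $S(\C)$ is covered by finitely many simply connected open sets $B$, on which $\bV$ is trivialized by parallel transport from a base point, with the following properties. The sets $B$ and the flat frames on them are definable in $\R_{\rm an,exp}$. The Hodge norm and a fixed euclidean norm $\|\cdot\|$ on $V$ agree up to a factor $(2\delta)^c$.
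\item[(c)] The Faltings height satisfies $h_F(A_s)\leq c\,h(s)$.
\end{itemize}
For $B$ one takes sectors in the charts of a normal crossing compactification. There, a flat frame differs from a frame of the canonical extension by polynomials in the logarithms of the coordinates.

In sections 2, 3 and 4, $A/S$ is in standard form. For $v\in V_\C$ and a given $B$, we set
$$S_v=\{s\in B:\ v\in\tK_s\}.$$

\section{Stationary classes and the period torsor}

\subsection{A consequence of the Ax--Schanuel theorem}
Let $Z'$ be a smooth connected variety mapping to $S$, on which the algebraic monodromy group $N$ of $\bH$ is connected. The frames $p:H_\C\to\sH_z$ which respect the $N$-invariant tensors form an algebraic $N$-torsor $P\to Z'$. It carries a flat connection with Galois group $N$, whose connection form we denote by $\eta$. Locally $p=p_0q$, with $p_0$ flat and $q\in N(\C)$, and then $\eta=q^{-1}dq$.

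Since $N$ is semisimple, the Ax--Schanuel theorem \cite[Th.~A]{BCFN} applies. It says that {\it if an irreducible subvariety $Q\subset P$ contains an irreducible analytic piece $\mathcal U$ of a horizontal leaf, whose projection is Zariski dense in $Z'$, then $\dim Q\geq\dim\mathcal U+\dim N$.}

\begin{prop}\label{arc}
Let $u\mapsto (s(u),\lambda(u))\in B\times V_\R$ be a real-analytic arc with $\lambda(u)\in\tK_{s(u)}$. Let $Z$ be the Zariski closure of the arc $s(u)$, assumed to be smooth along it, and let $N=N_Z$. Suppose that
\begin{enumerate}
\item either $\lambda(u)$ is semialgebraic,
\item or there is a subspace $R\subset V_\R$ with $\lambda(u)\in R\subset F^0_{s(u)}$ for all $u$.
\end{enumerate}
Then $\nc\lambda(u)=0$ for all $u$.
\end{prop}

\begin{proof}
Let $\Lambda\subset V_\C$ be the Zariski closure of the arc $\lambda(u)$. For general $u$,
\begin{equation}\label{tang}
T_{\lambda(u)}\Lambda\subset F^0_{s(u)} .
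\end{equation}
This is clear in case (2). In case (1), $\Lambda$ is a point or a curve, and $\lambda'(u)\in F^0_{s(u)}$ by \eqref{key}.

Take for $Z'$ a suitable finite \'etale cover of the smooth locus of $Z$. Let $p(u)\in P$ be the flat frame along the arc, and $Q$ its Zariski closure. We claim that $\eta:TQ\to\fn_\C$ is generically surjective. Let $\rho$ be its generic rank. For general $u$, the variety $Q$ is smooth at $p(u)$, and the map $q$ has constant rank $\rho$ on $Q$ near that point. So the leaf through $p(u)$ cuts out in $Q$ a submanifold of dimension $\dim Q-\rho$. It contains a piece of the arc, hence has Zariski dense projection. The Ax--Schanuel theorem gives $\rho\geq\dim N$, as claimed.

Let now $Y\subset P\times\Lambda$ be the Zariski closure of the arc $(p(u),\lambda(u))$. It dominates $Q$, so $\eta$ is also generically surjective on $Y$. The section $v=p\lambda$ of $\sV$ over $Y$ lies in $\tK$, as it does along the arc. By \eqref{key}, the form
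$$\nabla v=p\,(\eta\cdot\lambda+d\lambda)$$
has values in $F^0$. At a general point of the arc, the term $p\,d\lambda$ has values in $F^0$ by \eqref{tang}, and $\eta$ is surjective. Hence $\fn\lambda(u)\subset F^0_{s(u)}$. We conclude by \ref{nc}(1) and continuity.
\end{proof}

\subsection{Counting stationary classes}
If $N$ is a connected normal $\Q$-subgroup of $G$, the invariants $\bV_\Q^N$ form a subvariation. Let $\sN$ be the finite set of those $N$ for which the period map of $\bV_\Q^N$ is nowhere an immersion.

\begin{defn}
A vector $\lambda\in V_\R$ is {\it non-degenerate} if $\nc\lambda\neq0$ for all $N\in\sN$.
\end{defn}

By \ref{nc}(2), a rational vector is non-degenerate if and only if no $N\in\sN$ fixes it.

\begin{prop}\label{count}
There is a dense Zariski open subset $U\subset S_\C$ with the following properties.
\begin{enumerate}
\item If $s\in U\cap B$ and $\lambda\in\tK_s$ is real and non-degenerate, then $s$ is isolated in $S_\lambda$.
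\item For $\varepsilon>0$ and $t\geq 1$, there are $O_\varepsilon(t^\varepsilon)$ points $s\in U\cap B$ such that $\tK_s$ contains a non-degenerate $\lambda\in V_\Z$ with $\|\lambda\|\leq t$.
\end{enumerate}
\end{prop}

\begin{proof}
For a subspace $R\subset V_\R$, let $S_R$ be the set of $s\in B$ such that $R\subset F^0_s$ and $R\cap\tK_s$ contains a non-degenerate vector. Let $T$ be the union, over all $B$ and $R$, of the sets of non-isolated points of $S_R$. It is definable.

\smallskip
{\it Claim: $T$ is not Zariski dense.}

Otherwise, $T$ contains a Zariski dense connected real-analytic cell. By Baire's theorem, this cell is not covered by countably many proper subvarieties. So it contains a Hodge generic point $s_0$ at which the period maps of all the $\bV_\Q^N$ have maximal rank. Let $s_0$ be non-isolated in $S_R$. By curve selection and definable choice, there is a real-analytic arc $(s(u),\lambda(u))$ as in \ref{arc}(2), with $\lambda(u)$ non-degenerate and $s(u)\neq s_0$ tending to $s_0$.

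The Zariski closure $Z$ of $s(u)$ has positive dimension and contains $s_0$. So its generic Mumford--Tate group is that of $S$, and $N=N_Z$ is normal in $G$. The period map of $\bV_\Q^N$ is constant along $Z$, and $Z$ meets the open set where it has maximal rank. Hence $N\in\sN$. Applying \ref{arc} to a subarc, we contradict the non-degeneracy of $\lambda(u)$. This proves the claim.

\smallskip
Let $U$ be the complement of the Zariski closure of $T$. Taking $R=\R\lambda$ gives (1).

For (2), consider the definable set of pairs $(\lambda,s)\in V_\R\times(U\cap B)$ with $\lambda\in\tK_s$ non-degenerate. If the bound fails, the counting theorem \cite[Cor.~7.2]{HP} provides a real-analytic arc in this set, with $\lambda(u)$ semialgebraic and $s(u)$ non-constant. Pass to a subarc along which its Zariski closure $Z$ is smooth. By \ref{arc}(1), the algebra $\nc$ attached to $N_Z$ kills every $\lambda(u)$. By \ref{nc}(3), each $\lambda(u)$ then lies in $F^0_{s(u')}$ for every $u'$. So the arc $s(u)$ lies in $S_R$, where $R$ is the span of the $\lambda(u)$. It is thus contained in $T$, which is absurd.
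\end{proof}

\section{A height inequality}

\subsection{Negativity of the kernel}
Let $\bP(\sK)\subset\bP(\sE)$ be the bundles of lines, and let $\sO(1)$ be the dual of the tautological line bundle. We identify $\gr^0\sV_s$ with $V_s^{0,0}$, and write $\nabla=D+\theta+\theta^*$, where $D$ is the Chern connection of the Hodge metric. Let $v(z)$ be a nowhere vanishing holomorphic section of $\sK$ along a disc. Since $\theta v=0$, Griffiths' curvature formula \cite{Gr} reads
\begin{equation}\label{curv}
\partial_z\partial_{\bar z}\log|v|^2=\frac{|(D_zv)^\perp|^2+|\theta^*_{\bar z}v|^2}{|v|^2},
\end{equation}
where $\perp$ is the component orthogonal to $v$. So the curvature form $\varpi$ of $\sO(1)$ on $\bP(\sK)$ is semipositive.

\begin{lemma}\label{big}
Let $Y$ be an irreducible closed subvariety of $\bP(\sK)$. Assume that $Y$ contains a point $(s,[v])$, with $v\in V_s^{0,0}$, such that $s$ is isolated in $S_v$. Then $\sO(1)$ is big on the closure $\overline Y$ of $Y$ in $\bP(\sE)_\C$.
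\end{lemma}

\begin{proof}
The sets $S_v$ are the fibres of the holomorphic map $\tK_{|B}\to V_\C$ given by the flat trivialization. The points which are isolated in their fibre form an open set. So the assumption holds at all nearby points of $Y$. Among these, choose a smooth point near which $\varpi_{|Y}$ has constant rank.

If $\varpi_{|Y}$ were degenerate there, its kernel would define a foliation with complex leaves of positive dimension. Along a disc $(s(z),[v(z)])$ in a leaf, \eqref{curv} gives $D_zv\in\C v$ and $\theta^*v=0$. Thus $\nabla v$ is proportional to $v$, and $v$ is flat after rescaling. Since the disc is not a point, $s(z)$ is not constant, and it stays in $S_v$. This is a contradiction. So $\varpi_{|Y}$ is strictly positive somewhere.

On a resolution of $\overline Y$, the local weights $\log|v|^2$ are plurisubharmonic off the boundary. By \ref{std}(a) they are $O(\log(-\log|t|))$ near it, where $t$ is a local equation of the boundary. They therefore extend as plurisubharmonic functions. So $c_1(\sO(1))$ contains a closed positive current whose absolutely continuous part has positive volume. This implies bigness \cite[Th.~1.2]{Bo}.
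\end{proof}

\subsection{Integrality}
A point $s\in S(\Qb)$ extends to an $\sO_{k(s)}$-point of $\sS$. The lattice $s^*\sE$ defines norms $\|\cdot\|_w$ on $\gr^0\sV_s$ at the finite places $w$ of $k(s)$. We normalize them by $|p|_w=1/p$, and denote by $n_w$ the local degrees.

\begin{lemma}\label{int}
If $\lambda\in V_\Z$ is a non-zero Hodge class at $s$, its image in $\gr^0\sV_s$ satisfies
$$\frac1{d(s)}\sum_{w\nmid\infty}n_w\log\|\lambda\|_w\leq c\log(2d(s)).$$
\end{lemma}

\begin{proof}
Let $w$ divide $p$. Trivialize $\Z_p(1)$, and set $T=T_pA_s\otimes\sO_{\C_p}$. Consider the Hodge--Tate sequence
$$0\to\omega_s^\vee\otimes\C_p\to T\otimes\C_p\stackrel{\alpha}{\to}\omega_s\otimes\C_p\to0 .$$
Let $\mathcal G$ be the finite part of the $p$-divisible group of the semi-abelian model of $A_s^t=A_s$. The map $\alpha$ is induced by the surjection $T_pA_s\to T_p\mathcal G^D$, followed by the Hodge--Tate map of $\mathcal G$. By \cite[Th.~II.1.1]{Fa}, $\alpha(T)$ is contained in $\omega_s\otimes\sO_{\C_p}$, with cokernel killed by $p^{2/(p-1)}$. The Weil pairing identifies $T\cap\ker\alpha$ with the dual of $\alpha(T)$. So this lattice agrees with $\omega_s^\vee\otimes\sO_{\C_p}$ up to the same factor. Moreover, $T\cap\ker\alpha$ is a direct summand of $T$.

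It follows that the lattice induced by $V_\Z\otimes\sO_{\C_p}$ on the degree $0$ piece of the Hodge--Tate filtration agrees with $s^*\sE\otimes\sO_{\C_p}$ up to a factor $p^{c/(p-1)}$. By the theorem of Blasius and Wintenberger \cite{Bl}, the $p$-adic comparison isomorphism carries the \'etale component of $\lambda$ to its de Rham component. Passing to the graded pieces, we get
$$\|\lambda\|_w\leq p^{c/(p-1)} .$$

Now $\lambda$ is defined over $k(s)$. So $\|\lambda\|_w\in p^{\Z/e}$, where the ramification index $e$ is at most $d(s)$. Hence $\|\lambda\|_w\leq1$ as soon as $p-1>c\,d(s)$. The remaining primes contribute at most
$$\sum_{p\leq 1+cd(s)}\frac{c\log p}{p-1}=O(\log(2d(s))).\qedhere$$
\end{proof}

When $\bV=\End\bH$ the sum is simply $\leq0$, because endomorphisms extend to the semi-abelian model.

\subsection{The inequality}

\begin{thm}\label{height}
Let $s\in S(\Qb)$, and let $\lambda\in V_\Z$ be a non-zero stationary Hodge class at $s$ such that $s$ is isolated in $S_\lambda$. Then
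$$h(s)\leq c\log\big(2\,d(s)\,|\lambda|\big).$$
\end{thm}

If $S$ is a curve, the condition of isolation just means that $\lambda$ is not generic.

\begin{proof}
Let $y=(s,[\lambda])\in\bP(\sK)(\Qb)$. Up to a bounded function, its height with respect to $\sO(1)$ is
$$h_{\sO(1)}(y)=\frac1{d(s)}\sum_w n_w\log\|\lambda\|_w,$$
where the metric of $\sE$ is used at the archimedean places. At such a place, $\|\lambda\|_w\leq(2\delta)^c|\lambda|$ by \ref{std}(a) and \ref{abs}. The concavity of the logarithm and \ref{int} give
\begin{equation}\label{upper}
h_{\sO(1)}(y)\leq\log|\lambda|+c\log(2h(s))+c\log(2d(s)).
\end{equation}

Let $Y$ be an irreducible component of the Zariski closure of the set of all such $y$. By \ref{big}, $\sO(1)$ is big on $\overline Y$. So on a resolution of $\overline Y$, some power of $\sO(1)$ is the sum of an effective divisor and of the pull-back of the hyperplane class of $\bP^n$. Hence
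\begin{equation}\label{lower}
h(s)\leq c\,h_{\sO(1)}(y)+c
\end{equation}
outside a proper closed subset of $Y$. The same argument applies to the points $y$ which lie in this subset. By noetherian induction, \eqref{lower} holds for all $y$. It remains to combine it with \eqref{upper}, and to absorb the term $\log(2h(s))$.
\end{proof}

\section{Small Hodge tensors}

\subsection{The Masser--W\"ustholz estimates}
Let $s\in S(\Qb)\cap B$. We say that a quantity is {\it small} if it is at most $(2d(s)h(s))^c$. For instance $\delta(s)$ is small. So it is the same for a tensor to be small for the Hodge norm or for the euclidean norm.

By \ref{std}(c), the estimates of Masser and W\"ustholz take the following form.
\begin{itemize}
\item[(i)] The discriminant of $\End A_s$ for the Rosati form is small \cite{MW}. By Minkowski's theorem, $\End A_s\otimes\Q$ is thus spanned by small endomorphisms.
\item[(ii)] If $A'$ is isogenous to $A_s^{2g}$ over $k(s)$, there is a $k(s)$-isogeny $A_s^{2g}\to A'$ of small degree \cite[Th.~1.4]{GR}.
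\end{itemize}

\subsection{From endomorphisms to tensors}

\begin{prop}\label{small}
Let $\bW\subset\bV_\Q$ be a subvariation. The space of Hodge classes of $\bW_s$ is spanned by small elements of $V_\Z$.
\end{prop}

\begin{proof}
These classes form the kernel of the action of $\fm_s$ on a fixed rational subspace of $V_\Q$. By Cramer's rule, it suffices to show that $\fm_s$ is spanned by small integral matrices.

Set $T=H_1(A_s,\Z)$ and $\fm_\Z=\fm_s\cap\End T$. The space $\fm_{s,\R}$ is stable under adjunction for the Hodge metric. Hence the squared covolume of $\fm_\Z$ for this metric is the absolute value of its discriminant for the form $\Tr(xy)$. By Minkowski's theorem in the euclidean norm, it is enough to prove that {\it this discriminant is small}.

\smallskip
Let $E\subset\End T_\Q$ be the commutant of $\End A_s$, and $E_\Z=E\cap\End T$. The algebra $E$ is semisimple and contains $\fm_s$. By (i) and Cramer's rule, the discriminant $\Delta\neq0$ of $E_\Z$ for the trace form is small. Let $\sR_\ell\subset E_\Z\otimes\Z_\ell$ be the $\Z_\ell$-span of the image of ${\rm Gal}(\Qb/k(s))$, and let $\sR=\prod_\ell\sR_\ell$.

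\smallskip
{\it Claim: $qE_\Z\subset\sR$ for a small integer $q\geq1$.}

With Galois acting by left multiplication, $\widehat T=\End T\otimes\widehat\Z$ is the Tate module of $A_s^{2g}$. For $m\geq1$, the open submodule $T'=\sR+m\widehat T$ is the Tate module of an abelian variety isogenous to $A_s^{2g}$. By (ii), there is an endomorphism $\phi$ of $A_s^{2g}$ such that $\phi\widehat T$ is contained in $T'$ with small index $q$. Now $\phi$ commutes with left multiplication by $x\in E_\Z$, and $q\cdot1\in\phi\widehat T$. Hence $qx\in x\phi\widehat T\subset\phi\widehat T\subset T'$. As $E_\Z$ is saturated in $\End T$, we get
$$qE_\Z\subset\sR+mE_\Z\otimes\widehat\Z .$$
The bound on $q$ does not depend on $m$. So one $q$ works for infinitely many factorials $m$. Since $\sR$ is closed, the claim follows.

\smallskip
Fix a prime $\ell$. By \ref{abs}, the Galois image is a compact subgroup of $M_s(\Q_\ell)$. Over some finite extension $L$ of $\Q_\ell$, it lies in $\sM(\sO_L)$ for a split reductive model $\sM$ of $M_{s,L}$. This is a standard consequence of Bruhat--Tits theory, see \cite[Th.~4.8]{BHKT}.

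Both $\sR_\ell$ and $\Lie\sM$ preserve any $\sM$-stable lattice of $T\otimes L$. So $\Tr(xy)\in\sO_L$ for $x\in\sR_\ell$ and $y\in\Lie\sM$. By the claim, $q\Lie\sM$ lies in the dual of $E_\Z\otimes\sO_L$ in $E\otimes L$. Therefore
$$q\Delta\,\Lie\sM\subset\fm_\Z\otimes\sO_L .$$
Up to a unit, the discriminant of $\Lie\sM$ is a non-zero integer $\Delta_0$, computed on the Chevalley model over $\Z$. It does not depend on $\ell$, and it belongs to a finite list by \ref{types}. As $\ell$ is arbitrary, the discriminant of $\fm_\Z$ divides $(q\Delta)^{2\dim M_s}\Delta_0$, which is small.
\end{proof}

\section{Hodge loci to first order}

We return to an arbitrary abelian scheme $A$ over a smooth connected complex variety $S$, and fix a subvariation $\bW\subset\bV_\Q$. By \eqref{pull}, \'etale base changes do not affect the Zariski density of $\Sigma(\bW)$.

\subsection{Reduction to algebraic points}

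\begin{lemma}\label{spec}
If $A/S$ is defined over $\Qb$, then $\Sigma(\bW)$ is contained in the Zariski closure of $\Sigma(\bW)\cap S(\Qb)$.
\end{lemma}

\begin{proof}
Let $s\in\Sigma(\bW)$, and let $Z$ be its Zariski closure over $\Qb$. By \ref{abs}, $s$ is Hodge generic in $Z$. So the Hodge classes of $\bW_s$ extend, on a finite \'etale cover of the smooth locus of $Z$, to flat sections which are Hodge everywhere. As sections of $\sV$ they are defined over $\Qb$, because they are flat and have algebraic values at an algebraic point. They lie in $\tK$ at the $\Qb$-generic point $s$, hence everywhere.

The algebraic points $x\in Z$ with the same Mumford--Tate group as $s$ are Zariski dense in $Z$ \cite{No}\cite[5.2]{A2}. At such a point, the Hodge classes of $\bW_x$ are the values of our sections. They are stationary, and by analytic continuation they are not all generic. So $x\in\Sigma(\bW)$.
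\end{proof}

\begin{lemma}\label{spread}
If $\Sigma(\bW)$ is never Zariski dense for data $A/S$ defined over $\Qb$, then it is never Zariski dense.
\end{lemma}

\begin{proof}
Spread out $A/S$. Then $S$ is the fibre of a smooth morphism $S_1\to S_0$ of smooth connected $\Qb$-varieties over a $\Qb$-generic point of $S_0(\C)$, and $A$ extends to $S_1$. A very general point $x$ of $S$ is $\Qb$-generic in $S_1$, hence Hodge generic in $S_1$. So $\bW_x$ is stable under the connected monodromy group of $S_1$. After a finite \'etale cover, $\bW$ extends to a subvariation $\bW_1$ on $S_1$.

Let $s\in\Sigma(\bW)$, and let $Z$ be its $\Qb$-closure in $S_1$. The Hodge classes at $s$ stay Hodge along $Z$. The map $Z\to S_0$ is dominant, hence smooth at $s$, so that $T_sS_1=T_sS+T_sZ$. Therefore $s\in\Sigma(\bW_1)$. By hypothesis and \ref{spec}, $\Sigma(\bW_1)$ lies in a proper subvariety of $S_1$ defined over $\Qb$. Such a subvariety does not contain $S$.
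\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
The set $\Sigma(\bW)$ is not Zariski dense in $S$.
\end{thm}

\begin{proof}
By \ref{spread} we may work over $\Qb$. We argue by induction on $\dim S$; the set is empty if $S$ is a point. We may assume that $A/S$ is in standard form.

\smallskip
{\it Claim: for $N\in\sN$, the set $\Sigma(\bW^N)$ is not Zariski dense.}

The period map of $\bW^N$ has rank less than $\dim S$, and period maps factor through algebraic varieties \cite[Th.~1.1]{BBT}. So on a dense open subset of a finite \'etale cover of $S_\C$, we can write $\bW^N=\varphi^*\bW'$. Here $\varphi$ is a smooth morphism to a smooth complex variety $S'$ with $\dim S'<\dim S$.

Choose a smooth connected subvariety $S''$ of this cover, defined over $\Qb$, which is generically \'etale over $S'$. By induction, $\Sigma(\bW^N_{|S''})$ is not Zariski dense in $S''$. By \eqref{pull}, $\Sigma(\bW')$ is not Zariski dense in $S'$. A second application of \eqref{pull} proves the claim.

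\smallskip
Let $U$ be the open set of \ref{count}, from which we remove the closures of the $\Sigma(\bW^N)$ for $N\in\sN$. By removing further the Galois conjugates of the closure of the algebraic points of $S\smallsetminus U$, we may assume that $U(\C)\cap S(\Qb)$ is stable under ${\rm Gal}(\Qb/k)$.

The arithmetic fundamental group of $S$ normalizes $G_{\Q_\ell}$, and permutes its finitely many connected normal subgroups. After enlarging $k$, each $\bV^N\otimes\Q_\ell$ is therefore a subsheaf defined over $k$. Conjugation over $k$ then preserves the non-degeneracy of Hodge classes.

By \ref{spec}, it suffices to show that $\Sigma(\bW)$ has finitely many algebraic points in $U$. Let $s$ be such a point, and write $d=d(s)$, $h=h(s)$. By \ref{small}, there is a non-generic Hodge class $\lambda\in\bW_s\cap V_\Z$ with
$$|\lambda|\leq(2dh)^c .$$
It is stationary, since $s\in\Sigma(\bW)$.

It is also non-degenerate. Indeed, for $N\in\sN$ the Hodge classes of $\bW^N_s$ are all stationary, and $s\notin\Sigma(\bW^N)$. So they are all generic, and $\lambda$ is not one of them.

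By \ref{count}(1), $s$ is isolated in $S_\lambda$. Theorem \ref{height} gives $h\leq c\log(2dh)$, whence
\begin{equation}\label{final}
h\leq c\log(2d),\qquad|\lambda|\leq(2d)^c .
\end{equation}

The $d/[k:\Q]$ conjugates $s^\sigma$ lie in $U$. They carry the non-degenerate stationary integral classes $\lambda^\sigma$. Since $\delta(s^\sigma)\leq dh$, we get $\|\lambda^\sigma\|\leq(2d)^c$ from \ref{std}(b). By \ref{count}(2), $d=O_\varepsilon(d^{c\varepsilon})$ for every $\varepsilon>0$. So $d$ is bounded, and $h$ is bounded by \eqref{final}. We conclude by Northcott's theorem.
\end{proof}

\section{The case of Shimura varieties}

\subsection{Tangency with the special closure}
Let $X$ be a connected Shimura variety of neat level. The local branches of its special subvarieties are smooth. We say that a subvariety $Y$ is {\it tangent} to a special subvariety $Z$ at a smooth point $s$ of $Y$ if $T_sY$ is contained in the tangent space of a branch of $Z$ at $s$. We denote by $\langle s\rangle$ the smallest special subvariety containing $s$.

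\begin{thm}\label{shim}
Assume that $X$ is of abelian type. Let $Y\subset X$ be an irreducible complex subvariety, contained in no proper special subvariety. The set of points $s$ such that $\langle s\rangle\neq X$ and $Y$ is tangent to $\langle s\rangle$ at $s$ is not Zariski dense in $Y$.
\end{thm}

\begin{proof}
The statement is unchanged by passing to a finite \'etale cover of $X$ which is again a Shimura variety. So we may assume that $X$ is of Hodge type. Let $S$ be the smooth locus of $Y$, with the induced abelian scheme. Choose $\bV$ so large that each $M_s$ is the pointwise stabilizer of the Hodge classes of $\bV_s$.

These classes stay Hodge along any branch of $\langle s\rangle$. If $Y$ is tangent to $\langle s\rangle$, they are thus stationary on $S$. If they were all generic on $S$, then $M_s$ would be the generic Mumford--Tate group of $Y$, hence of $X$, and we would have $\langle s\rangle=X$. So our set is contained in $\Sigma(\bV_\Q)$, and \ref{main} applies.
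\end{proof}

\subsection{Curves}

\begin{thm}\label{curves}
Let $C$ be an irreducible complex curve in $X$, contained in no proper special subvariety. Let $\mathcal T$ be the set of points where $C$ is tangent to some proper special subvariety.
\begin{enumerate}
\item If $X$ is of abelian type, all but finitely many points of $\mathcal T$ lie on special subvarieties of codimension $\geq2$.
\item If $X$ is a Shimura surface, a Hilbert modular variety, or $Y(1)^n$, then $\mathcal T$ is finite.
\end{enumerate}
\end{thm}

\begin{proof}
Let $C$ be tangent at $s$ to a proper special subvariety $Z$. If $\langle s\rangle$ has codimension $1$, it is equal to $Z$. So (1) follows from \ref{shim}.

For (2), we may discard the special points of $C$, which are finite in number by the Andr\'e--Oort theorem \cite{Ts}. Every Shimura surface is of abelian type, so this case follows from (1).

\smallskip
Let $X$ be the Hilbert modular variety of a field $F$ of degree $g$. Let $L$ be the derived group of the generic Mumford--Tate group of $Z$; the latter group is then $\mathbb G_m\cdot L$. The algebra $\Lie L_\C$ is semisimple, non-zero and defined over $\Q$, so it surjects onto each factor of $\mathfrak{sl}_2^g$. By Goursat's lemma, it is a product of diagonals, indexed by the blocks of a Galois-stable partition of the embeddings of $F$. This partition corresponds to a subfield $F_1$, and $F_1\neq F$ because $Z\neq X$.

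Set $\bW=\End_{F_1}\bH_\Q$. The Hodge classes of $\bW$ at a non-special point of $Z$ do not depend on that point. Indeed, the derived Mumford--Tate group of the point still surjects onto each diagonal $SL_2$, so it has the same commutant in $\bW$ as $L$. These classes form a space of dimension $g[F:F_1]>g$, whereas the generic ones on $C$ are the elements of $F$. Hence $s\in\Sigma(\bW)$ for the family over $C$. There are finitely many $F_1$, and \ref{main} applies to each.

\smallskip
Let $X=Y(1)^n$. We may assume that $Z$ is a divisor, given either by $x_i=a$ with $a$ a singular modulus, or by a modular equation $\Phi_m(x_i,x_j)=0$. In the first case $x_i$ is not constant on $C$, and $dx_i$ vanishes at $s$. This leaves finitely many $s$.

In the second case $(x_i,x_j)$ maps $C$ onto a non-special curve, which has finitely many special points \cite{A3}. Choose elliptic schemes $E_i$ with invariants $x_i$ on an \'etale cover of a dense open subset of $C$. At the remaining points $\Hom(E_{i,s},E_{j,s})$ has rank one. Its generator is stationary by tangency, and it is not generic. So $s\in\Sigma(\bW)$ for $\bW=\Hom(H_1(E_i),H_1(E_j))_\Q$, and \ref{main} applies again.
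\end{proof}

Concretely, let $x(t)$ and $y(t)$ be non-constant complex rational functions which satisfy no modular equation. Then {\it outside a finite set independent of $m$, all the zeros of $\Phi_m(x(t),y(t))$ are simple}. This follows from the case of $Y(1)^2$, since the singular points of the plane curve $\Phi_m=0$ are special.

\subsection{Noether--Lefschetz loci of K3 surfaces}

\begin{cor}\label{k3}
Let $\mathcal X\to S$ be a smooth projective family of K3 surfaces over a smooth connected complex variety, with generic Picard number $\rho$. There is a dense Zariski open subset $U\subset S$ such that, if $s\in U$ and $\rho(\mathcal X_s)>\rho$, some line bundle on $\mathcal X_s$ does not extend to the first infinitesimal neighbourhood of the fibre. If $\rho(\mathcal X_s)=\rho+1$, the Noether--Lefschetz locus through $s\in U$ is a smooth divisor at $s$, as a scheme.
\end{cor}

\begin{proof}
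After a finite \'etale base change, the Kuga--Satake construction \cite{D2} embeds the variation $\bW=H^2_{\rm prim}(\mathcal X_s,\Q(1))$ into $\End\bH_\Q$ for some abelian scheme. A line bundle extends to first order exactly when its class is stationary. The first assertion is thus \ref{main}. If the jump is one, the locus is defined by a single equation, whose differential is $\theta(\lambda)\neq0$ for a new class $\lambda$.
\end{proof}

\begin{rem}\label{limit}
Theorem \ref{main} assumes that {\it all} the Hodge classes of $\bW_s$ are stationary. We expect that one non-generic stationary class should suffice, but we cannot prove it. The inequality \ref{height} holds for such a class. What is missing is a bound for its norm, since it need not belong to a small basis.

The difficulty is of Zilber--Pink type. Consider a one-parameter family of K3 surfaces over $\Q$. Let $s$ be a rational point whose fibre has two line bundles defined over $\Q$, independent modulo the generic ones. Their obstructions lie in the $\Q$-line $\Omega^1_{S,s}\otimes H^2(\mathcal X_s,\sO)$. So a non-trivial integral combination of the two classes is stationary. The stronger statement would therefore imply that there are only finitely many such $s$, which is a case of the Zilber--Pink conjecture.
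\end{rem}

\end{sloppypar}
\end{document}
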